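\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{outline}[theorem]{Outline}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\dd}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Rational Approximation of Algebraic Matrix Functions\\ and Harmonic Maps to Buildings}
\author{Claude}
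\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A capacity is attached to an algebraic matrix function which is holomorphic on the unit circle and has no branch point over it. It is the energy of a harmonic map from a branched cover of the disc to a Euclidean building. For a scalar function the map takes values in a tree, and one recovers half of the minimal condenser capacity of Gonchar, Rakhmanov and Stahl.

The main theorem states that the $n$-th Hankel singular value of the function lies between two constant multiples of $\exp(-n/\capa)$. The same holds for the error of best uniform rational approximation of McMillan degree $n$. This extends the Gonchar--Rakhmanov theorem to matrices of any size, and gives the exact order of decay rather than the $n$-th root. No general position hypothesis is made on the branch points in the disc. The proof rests on a maximum principle which is uniform in a large parameter.
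\end{abstract}

\tableofcontents

\section{Introduction}

The speed at which an analytic function can be approximated by rational functions has been studied from two sides, operator theory and potential theory. Two results stand out:
\begin{enumerate}
\item The theorem of Adamyan, Arov and Krein \cite{AAK}, which identifies the error of best meromorphic approximation on the circle with a singular value of a Hankel operator.
\item The theorem of Gonchar and Rakhmanov \cite{GR}, based on work of Stahl \cite{Stahl}, which computes the geometric rate of best approximation of a function with branch points.
\end{enumerate}
The first was extended to matrix functions long ago \cite{Glover,Treil,Peller}. It underlies model reduction for systems with several inputs and outputs, where the degree of a rational function is replaced by the McMillan degree, that is, the dimension of the state space. The second has, to our knowledge, no matrix counterpart in the literature: for a general algebraic matrix function, even the existence of a rate of decay is missing. The purpose of this paper is to solve this problem.

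Let $\dd$ be the unit disc and $\TT$ its boundary. Let $F$ be a $p\times q$ matrix function, holomorphic near $\TT$. Its \emph{Hankel operator} is
$$
H_F:H^2(\cc^q)\rightarrow L^2(\TT,\cc^p)/H^2(\cc^p),\qquad f\mapsto Ff .
$$
We write $s_0(F)\geq s_1(F)\geq\cdots$ for its singular values, and we ask:
\begin{itemize}
\item[---] \emph{if $F$ is algebraic, how fast does $s_n(F)$ tend to zero?}
\end{itemize}

\subsection{The scalar case and trees}

For $p=q=1$ one has
\begin{equation}\label{GRformula}
\lim s_n(F)^{1/n}=\exp(-2/\mathcal C).
\end{equation}
Here $\mathcal C$ is the least capacity of a condenser $(\TT,S)$, where $S\subset\dd$ is a compact set outside which $F$ is single-valued. We refer to \cite{GR}, and to Baratchart, Stahl and Yattselev \cite{BSY} for the behavior of the approximants. Finer asymptotics have been obtained under hypotheses on $S$ and on the jump of $F$, for instance by Andersson for Markov functions \cite{Andersson} and by Aptekarev when $S$ is one arc \cite{Aptekarev}.

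The extremal condenser can be viewed as a harmonic map to a star-shaped tree. The tree has one ray for each branch of $F$, and the preimage of its vertex is the cut $S$.

Applying \eqref{GRformula} to the entries of a matrix gives bounds which do not match, because one pole can serve several entries at once. How much is gained in this way depends on the linear relations between the branches. A similar difficulty arises for Hermite--Pad\'e polynomials, where Nuttall \cite{Nuttall} proposed to replace the cut by a Riemann surface with several sheets. We replace the tree by a building.

\subsection{Matrix functions and harmonic maps to buildings}

\begin{definition}
A matrix function $F$, holomorphic near $\TT$, is \emph{admissible} if it becomes meromorphic on a connected finite Galois cover $z:X\rightarrow\{|z|<R_0\}$, with $R_0>1$, which is branched only over points of $\dd$.
\end{definition}

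Every algebraic $F$ which is holomorphic near $\TT$, and has no branch point over $\TT$ on any sheet, is admissible.

Let $G$ be the Galois group, let $K$ be the field of meromorphic functions on $X$, and put $r=p+q$ and $V=K^q\oplus K^p$. We give $K$ the \emph{trivial} valuation. The space $\B(V)$ of real filtrations of $V$, or additive norms, is a Euclidean building on which $G$ acts by isometries.

For $x\in z^{-1}(\TT)$, let $F_x$ be the matrix over $K$ whose germ at $x$ is $F\circ z$. Put
$$
W_x=\{(bF_x,-b)\;:\; b\in K^p\}\subset V .
$$
Let $\nu_x$ be the norm which equals $-1$ on $W_x-\{0\}$ and $0$ on $V-W_x$. It is constant on each component of $z^{-1}(\TT)$.

\begin{definition}\label{capacity}
Let $h:z^{-1}(\overline\dd)\rightarrow\B(V)$ be the harmonic map with boundary values $\nu_x$. The \emph{capacity} of $F$ is
$$
\capa(F):=\frac{1}{2\pi|G|}\int |\nabla h|^2 .
$$
\end{definition}

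The capacity vanishes exactly when all the $W_x$ coincide. This means that $F$ extends to a single-valued meromorphic function in $\dd$, and then $H_F$ has finite rank. In all other cases we have the following.

\begin{theorem}\label{main}
Let $F$ be an admissible matrix function which does not extend to a single-valued meromorphic function in $\dd$. There is a constant $C$ such that, for all $n\geq0$,
$$
C^{-1}e^{-n/\capa(F)}\leq s_n(F)\leq C\,e^{-n/\capa(F)} .
$$
\end{theorem}

Equivalently, the number of singular values larger than $e^{-t}$ is $t\capa(F)+O(1)$. Comparison with \eqref{GRformula} shows that $\capa(F)=\mathcal C/2$ in the scalar case.

\begin{corollary}\label{rational}
Let $E\subset\cc$ be a segment, or a closed Jordan domain with analytic boundary. Let $\varphi$ map $\dd$ conformally onto the complement of $E$ in the sphere. Let $F$ be an algebraic matrix function which is holomorphic near $E$, is not rational, and has no branch point over $\partial E$. Then the uniform distance on $E$ from $F$ to the rational matrix functions of McMillan degree at most $n$ lies between two constant multiples of $e^{-n/\capa(F\circ\varphi)}$.
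\end{corollary}

\begin{remark}
It follows from the definition that the capacity is additive under direct sums. It is also unchanged by invertible linear fractional transformations of $F$ with rational matrix coefficients, as long as the result is admissible. Indeed these act on $\B(V)$ by isometries.
\end{remark}

\subsection{A maximum principle with a large parameter}

A pair $Q=(Q_1,Q_2)$ of holomorphic vector functions on the disc is a linear form on $V$. To say that $Q_1=O(1)$ and $FQ_1-Q_2=O(e^{-t})$ on $\TT$ is to say that $Q$ is bounded for the norm $t\nu_x$. We will show that $Q$ is then bounded for the norm $th$ inside the disc, uniformly in $t$, away from a finite set. Both inequalities of Theorem \ref{main} come from this principle.

The difficulty lies at the singular points of $h$. The usual approach would be to construct a local model from special functions, which requires knowing the type of the singularity. Here the singularities are arbitrary, and the coefficients of the linear relations between the branches may vanish at them. We deal with this by means of a second harmonic map. It is defined on a rescaled neighborhood of the singular point, and takes values in the Bruhat--Tits building for the order of vanishing at that point.

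Several ingredients come from earlier work. The regularity theory of harmonic maps to buildings is due to Gromov and Schoen \cite{GS}. It was extended to buildings which are not locally finite by Breiner, Dees and Mese \cite{BDM}; see also \cite{BD}. We need a quantitative form in dimension two, and give a direct proof, using an iteration modelled on that of \cite{GS}. The spectral cover of a harmonic map, and the fact that non-critical paths go into single apartments, are used as in Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. The existence proof in \S\ref{stokes} follows the familiar scheme in which divergence produces a subobject \cite{Simpson}. Lemma \ref{slopes} is a version of Simon's three annulus argument \cite{Simon}.

\subsection{Organization, notation and conventions}

In \S\ref{norms} we collect what is needed about norms and harmonic maps. In \S\ref{charts} we show that a harmonic map from a surface is described by flat charts, also near its singular points. The second harmonic map is constructed in \S\ref{stokes}, and the local maximum principle is proved in \S\ref{maximum}. Theorem \ref{main} and its corollary are deduced in \S\ref{hankel}. An example is computed in \S\ref{example}.

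\begin{itemize}
\item[--] Norms are written additively, that is, as logarithms of ultrametric norms.
\item[--] The parameter $t$ is real and large. Constants $C$ may change from line to line. They depend neither on $t$ nor on the holomorphic section being estimated.
\item[--] At a puncture with local coordinate $x$ we use the cylinder coordinate $w=\tau+i\theta$, where $x=e^{-w}$. A \emph{sector} is a half-strip $\{\tau>\tau_0,\ \theta\in I\}$.
\item[--] A \emph{cyclic cover} of the circle is a finite cover by open arcs $I_\ell$ in which only consecutive arcs meet.
\end{itemize}

\section{Norms and Harmonic Maps}\label{norms}

This section fixes notation and records two elementary lemmas.

\subsection{The building of norms}

Let $K$ be a field with a valuation $\ord$ whose value group $\Lambda\subset\rr$ is discrete, possibly zero. Let $V$ be a $K$-vector space of dimension $r$. A \emph{norm} is a function $\nu:V\rightarrow\rr\cup\{-\infty\}$ admitting an \emph{orthogonal basis} $(v_i)$, meaning that
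$$
\nu\Big(\sum a_iv_i\Big)=\max_i\,(\nu(v_i)-\ord a_i).
$$
We use the following standard facts \cite{Parreau,BE}.

\begin{itemize}
\item[(N1)] A norm induces norms on subspaces, duals and exterior powers. It has an orthogonal basis adapted to any given subspace. Two norms $\nu,\nu'$ have a common orthogonal basis, and the numbers $\nu'(v_i)-\nu(v_i)$, ordered as $\mu_1\geq\cdots\geq\mu_r$, do not depend on it.
\item[(N2)] With the distance $d=(\sum\mu_i^2)^{1/2}$, the set $\B(V)$ of norms is a complete CAT(0) space. Geodesics are affine in a common orthogonal basis. If $V=A\oplus B$, the \emph{split} norms form a closed convex subset $\B(A)\times\B(B)$. An extension of trivially valued fields embeds one building isometrically in the other.
\item[(N3)] If $\Lambda\neq0$, then for $g\in\GL(V)$ there is a geodesic $\nu(\theta)$, of constant and possibly zero speed, with $\nu(\theta+2\pi)=g\nu(\theta)$. This is the semisimplicity of polyhedral isometries \cite{Bridson}.
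\end{itemize}

\subsection{Finsler distances}

Put $M_k(\nu,\nu')=\mu_1+\cdots+\mu_k$. This is the logarithm of the operator norm of the identity of $\bigwedge^kV$, from $\nu$ to $\nu'$, so it satisfies the triangle inequality. For a subspace $A$ of dimension $k$, choose a generator $\mathbf a$ of $\bigwedge^kA$ and put $u_A(\nu)=\nu(\mathbf a)$. Then
\begin{equation}\label{basic}
M_r(\nu,\nu')-M_{r-k}(\nu,\nu')\leq u_A(\nu')-u_A(\nu)\leq M_k(\nu,\nu').
\end{equation}

Along geodesics, $u_A$ and $M_k$ are maxima of affine functions. So they are convex Lipschitz functions on $\B(V)$ and $\B(V)\times\B(V)$ respectively. The function $u_V$ is affine.

If $V=A\oplus B$, and the generators are chosen compatibly, put
$$
\delta=u_A+u_B-u_V .
$$
This function is nonnegative and vanishes exactly on the split norms. By the ultrametric inequality, \emph{a norm whose sets of values on $A-\{0\}$ and $B-\{0\}$ are disjoint is split.}

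\begin{lemma}\label{separation}
Suppose that $\mu_k-\mu_{k+1}=\gamma>0$ for the pair $\nu,\nu'$. In a common orthogonal basis, let $A$ be spanned by the vectors belonging to $\mu_1,\dots,\mu_k$, and $B$ by the others. If $d(\eta,\nu)+d(\eta',\nu')<\gamma/2k$, then
$$
M_k(\eta,\eta')=u_A(\eta')+u_B(\eta)-u_V(\eta).
$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the coordinate projection of $\bigwedge^kV$ onto $\bigwedge^kA$. From $\nu$ to $\nu'$, the logarithmic norms of $\Pi$ and $1-\Pi$ differ by $\gamma$. Each changes by less than $\gamma/2$ when we pass to $\eta,\eta'$. So the identity has the same norm as $\Pi$, and this is the right hand side.
\end{proof}

\subsection{Harmonic maps}

Harmonic maps are continuous local minimizers of the energy of Korevaar and Schoen \cite{KS}. We use the following results. They apply in the same way to sections of a flat bundle with fiber $\B(V)$.

\begin{itemize}
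\item[(H1)] On a compact surface with smooth nonempty boundary, the Dirichlet problem has a unique solution, and it is locally Lipschitz in the interior \cite{KS}. For Lipschitz data it is continuous up to the boundary \cite{Serbinowski}. The energy is convex, and the midpoint of two maps $f,f'$ has energy at most $\frac12E(f)+\frac12E(f')-\frac14\int|\nabla d(f,f')|^2$.
\item[(H2)] The composition of a harmonic map with a convex Lipschitz function is subharmonic \cite{Fuglede}.
\end{itemize}

Harmonicity is preserved by conformal and anticonformal changes of variable, and a map to a product is harmonic if and only if its components are. In particular $M_k(h,h')$ and $d(h,h')$ are subharmonic when $h$ and $h'$ are harmonic. By the maximum principle, harmonic maps minimize energy on compact subdomains, and locally uniform limits of harmonic maps are harmonic.

\begin{lemma}\label{reflection}
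Let $h$ be harmonic on $\dd$, let $|e|=1$ and $\eta\geq0$. Suppose that $M_j(h(z),h(z+se))\leq sm+\eta$ whenever $s\geq0$ and both points are in $\dd$. Then
$$
M_j(h(z),h(z+se))\leq s(m+C\eta)
$$
whenever $s\geq 0$ and both points are in $\frac12\dd$. In particular the Lipschitz constant of $h$ on $\frac12\dd$ is at most $C\operatorname{diam}h(\dd)$.
\end{lemma}

\begin{proof}
Fix $z_0\in\frac12\dd$. The function
$$
\zeta\mapsto M_j\big(h(z_0-e\bar\zeta),h(z_0+e\zeta)\big)-2m\re\zeta
$$
is subharmonic on the half-disc $|\zeta|<\frac12$, $\re\zeta>0$. It is at most $\eta$, and it vanishes on the diameter. So it is at most $C\eta\zeta$ for small real $\zeta>0$. Now subdivide the segment and use the triangle inequality.
\end{proof}

\section{Spectral Covers and Flat Charts}\label{charts}

\begin{definition}
A \emph{flat chart} for a map $h$ to $\B(V)$ is a connected open set together with a basis $(v_i)$ which is orthogonal for $h(z)$ at all its points, and such that the functions $\lambda_i(z)=h(z)(v_i)$ are harmonic.
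\end{definition}

Suppose that $(v_i)$ is orthogonal for a norm, with values $\lambda_i$, and that $v_i'=\sum g_{ij}v_j$. Then $(v_i')$ is orthogonal with values $\lambda_i'$ if and only if
\begin{equation}\label{transition}
\lambda_j-\ord g_{ij}\leq\lambda'_i\qquad\text{for all } i,j,
\end{equation}
and the corresponding inequalities hold for $g^{-1}$. At each point the $\lambda_i$ are determined up to order and modulo $\Lambda$. By Baire's theorem and analyticity, the same is true of their germs.

The goal of this section is to cover the domain of a harmonic map, minus a discrete set, by flat charts, using finitely many near each puncture.

\subsection{A splitting lemma}

\begin{lemma}\label{splitting}
Given $r$ and $g>0$, there is $\eta>0$, independent of the valued field, with the following property. Let $\kappa_1\geq\cdots\geq\kappa_r$ satisfy $\kappa_k-\kappa_{k+1}\geq g$, and put $m_j=\kappa_1+\cdots+\kappa_j$. Let $V=A\oplus B$ with $\dim A=k$, and let $h:\dd\rightarrow\B(V)$ be harmonic. Suppose that $\delta\circ h\leq\eta$, and that for all $j$ and all $z,z+s\in\dd$ with $s\geq0$,
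$$
|M_j(h(z),h(z+s))-sm_j|\leq\eta,\qquad |u_A(h(z+s))-u_A(h(z))-sm_k|\leq\eta .
$$
Then $h$ is split on $\frac18\dd$.
\end{lemma}

\begin{proof}
We regard $u_A$, $u_B$ and $\delta$ as subharmonic functions on $\dd$. Put $\phi=u_A-u_B$ and $\sigma=2m_k-m_r$, and let $\partial$ be the horizontal derivative. Since $u_V$ is harmonic, $|\Delta\phi|\leq\Delta\delta$ as measures. By \eqref{basic} and Lemma \ref{reflection}, applied to $M_r$ in both directions,
$$
\partial\phi\leq\sigma+C\eta\qquad\text{almost everywhere on }\tfrac12\dd .
$$

We claim that $\partial\phi\leq\sigma-g+C\eta$ almost everywhere on $\{\delta>0\}\cap\frac12\dd$. Let $\delta(z)>0$ and let $s>0$ be small. Let $\mu^A_i$ and $\mu^B_j$ be the numbers of (N1) for the restrictions of $h(z)$ and $h(z+s)$ to $A$ and to $B$. The norm $h(z+s)$ is not split, so it takes a common value on $A-\{0\}$ and $B-\{0\}$. Hence some $\mu_i^A-\mu_j^B$ is a difference of two values of $h(z)$. These differences form a discrete set, and $\mu_i^A-\mu_j^B=O(s)$. So $\mu_i^A=\mu_j^B$ for small $s$.

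By \eqref{basic}, the other $\mu^A$ have sum at most $M_{k-1}$, and the other $\mu^B$ have sum at least $M_r-M_{k+1}$. Therefore
$$
\phi(z+s)-\phi(z)\leq M_{k-1}+M_{k+1}-M_r\leq s(\sigma-g+C\eta),
$$
which proves the claim.

Fix $z_0\in\frac18\dd$. Let $D_j$ be the disc of radius $2^{-j}$ about $z_0$. Let $\delta_j$ be the supremum of $\delta$ on $D_j$, and $a_j$ the mean of $\sigma-\partial\phi$ on $D_j$. Integrating along horizontal chords gives $|a_2|\leq C\eta$. Writing $\phi$ on $D_j$ as a harmonic function plus a logarithmic potential gives
$$
|a_{j+1}-a_j|\leq C2^j\,\Delta\delta(D_j)\leq C2^j\delta_{j-1}\qquad(j\geq2).
$$
By the claim, $\delta$ is positive on a proportion at most $(a_j+C\eta)/g$ of $D_j$. The mean value inequality then gives
$$
\delta_{j+1}\leq 4g^{-1}(a_j+C\eta)\,\delta_j .
$$
For small $\eta$, induction yields $\delta_j\leq16\eta\,4^{-j}$ and $|a_j|\leq C\eta$ for all $j\geq2$. Hence $\delta(z_0)=0$.
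\end{proof}

\subsection{The spectral cover}

\begin{proposition}\label{regularity}
Let $h$ be a harmonic map from a plane domain to $\B(V)$. There is a monic polynomial $\chi(z,y)$ of degree $r$ in $y$, with holomorphic coefficients, whose roots in any flat chart are the $\partial\lambda_i/\partial z$. Every point near which the number of distinct roots is constant lies in a flat chart. In particular, the points lying in no flat chart form a discrete closed set.
\end{proposition}

\begin{proof}
We use induction on $r$. Subtracting a harmonic function from all the values of $h$, we may assume that $u_V\circ h=0$. We first show that at each point $z_0$, either $h$ is split near $z_0$ for some nontrivial decomposition, or its Lipschitz constant on the disc of radius $\rho$ about $z_0$ tends to zero with $\rho$.

Put $h_\rho(z)=\rho^{-1}h(z_0+\rho z)$, rescaling the valuation as well. Along a sequence $\rho\rightarrow0$, the functions $M_j(h_\rho(z),h_\rho(z+e))$ converge locally uniformly on $\cc^2$. For fixed $e$ the limit is bounded and subharmonic in $z$, so it is a constant $c_j(e)$.

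The functions $c_j$ are Lipschitz and subadditive, and $c_r=0$. As in Lemma \ref{reflection}, $c_j(2e\re\zeta)$ is subharmonic in $\zeta$. So $c_j$ is convex on each line through the origin. Together with subadditivity, this makes $c_j$ positively homogeneous.

If $c_1=0$, Lemma \ref{reflection} gives the second alternative. Otherwise, after a rotation, $c_1(1)>0$ and all the $c_j$ are differentiable at $1$. The numbers $\kappa_j=c_j(1)-c_{j-1}(1)$ decrease and are not all equal, so $\kappa_k>\kappa_{k+1}$ for some $k$.

Define $A$ and $B$ from the pair $h_\rho(-R),h_\rho(R)$ as in Lemma \ref{separation}. Let $R$ be large, and then $\rho$ small. Apply \eqref{basic} from $-R$ to $z$ and from $z$ to $R$. For $|z|\leq1$ we get
$$
c_k(2R)-c_k(R-z)-o(1)\leq u_A(h_\rho(z))-u_A(h_\rho(-R))\leq c_k(R+z)+o(1).
$$
Both sides equal $Rc_k(1)+dc_k(z)+o(1)$, where $dc_k$ is the differential at $1$. The same holds with $-u_B$ in place of $u_A$. Since $h_\rho(-R)$ is split, the hypotheses of Lemma \ref{splitting} hold, and we have the first alternative.

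On the open set $\Omega$ where the first alternative holds, define $\chi$ as the product of the polynomials of the summands. This is consistent, because flat charts are dense in $\Omega$. Outside $\Omega$ put $\chi=y^r$. The roots are bounded by the local Lipschitz constant, so the coefficients are continuous. Each of the lower coefficients is holomorphic where it is nonzero. By Rad\'o's theorem it is holomorphic everywhere.

Finally, suppose that the number of distinct roots is constant near $z_0$. If $z_0\in\Omega$, the same holds for both summands, and we conclude by induction. If not, then $\chi=y^r$ near $z_0$, since the roots have sum zero. So $h$ has zero infinitesimal Lipschitz constant at all points near $z_0$, and is constant there.
\end{proof}

\subsection{Charts at a puncture}

Let us call \emph{small} a convergent power series in $e^{-w/m}$, for some integer $m\geq1$, without constant term.

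\begin{proposition}\label{ends}
Let $h$ be harmonic on the half-plane $\tau>0$, with $h(w+2\pi i)=gh(w)$ for some $g\in\GL(V)$. Suppose that $h(w)$ is at bounded distance from $\nu(\theta)$, where $\nu$ is a geodesic of constant, possibly zero, speed. Then every direction $\theta_0$ lies in a sector which is a flat chart, with
$$
\lambda_i=a_i\theta+b_i+\re\varrho_i(w),\qquad \varrho_i\ \text{small}.
$$
\end{proposition}

\begin{proof}
By Lemma \ref{reflection}, $h$ is Lipschitz for $\tau\geq1$. The same lemma, on discs of radius $\tau/2$ and with $m=0$, shows that its horizontal derivative is $O(1/\tau)$. So the coefficients of $\chi$ are bounded and periodic. For large $\tau$ its roots are Puiseux series in $e^{-w}$, and distinct roots do not meet. By Proposition \ref{regularity} and analytic continuation, there are functions $\lambda_i$ of the stated form on a half-plane such that every point lies in a flat chart with these functions. It remains to find one basis which serves on a whole sector.

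Consider the functions $\lambda_i-\lambda_j-\gamma$ with $\gamma\in\Lambda$. Take a thin sector around $\theta_0$ with $\tau_0$ large. Looking at leading terms, we see that each of them is identically zero, or nowhere zero, or vanishes exactly on a graph $\theta=\theta(\tau)$. There are finitely many such graphs. They tend to $\theta_0$ and are analytic in $e^{-\tau/m}$, so we may assume that any two are equal or disjoint.

Condition \eqref{transition} depends only on the signs of these functions. So a basis which serves at one point serves on the whole graph, or complementary region, containing it. It is therefore enough to treat one segment crossing the sector. After shrinking the sector, we can choose its direction so that every nonconstant $\lambda_i-\lambda_j$ is strictly monotone along it. This is a non-critical path, up to multiplicities, in the sense of \cite[\S3.2]{KNPS}.

Cover the segment by finitely many charts. Suppose that a basis $v$ serves up to a point $w_1$ lying on none of the graphs, and that $v'=\Gamma v$ serves on an interval starting at $w_1$. Group the indices into blocks according to $d\lambda_i$, and order the blocks by the derivative along the segment. At $w_1$, the inequalities \eqref{transition} for $\Gamma$ are strict outside the diagonal blocks. Block Gaussian elimination therefore gives $\Gamma=\Gamma_+\Gamma_-$, where the factors are block triangular in opposite senses and satisfy \eqref{transition} at $w_1$, as do their inverses.

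We choose the senses so that, by monotonicity, the inequalities persist before $w_1$ for $\Gamma_-^{\pm1}$ and after $w_1$ for $\Gamma_+^{\pm1}$. Then $\Gamma_-v=\Gamma_+^{-1}v'$ serves on both intervals. Finitely many such steps finish the proof.
\end{proof}

\begin{remark}\label{positive}
If $a\theta+b+\re\varrho$ is nonnegative and not identically zero on a sector, then its leading term is strictly positive on every smaller closed sector. The same holds if a term $\re(ce^{\alpha w})$ with $\alpha>0$ is added. When we use this fact, we shrink the arcs of a cover slightly without further mention.
\end{remark}

\section{Stokes Systems and the Bruhat--Tits Building}\label{stokes}

In this section $K$ is the field of meromorphic germs at $x=0$, and $\ord$ is the order of vanishing. We construct harmonic maps on $\cc^*$, with coordinate $\xi$, having prescribed growth at infinity. The data are Stokes structures in the sense of Deligne and Malgrange \cite{Sabbah}, with coefficients in $K$.

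\begin{definition}
Fix an integer $\alpha\geq1$ and numbers $c_1,\dots,c_r\in\cc$. A matrix in $\GL_r(K)$ is \emph{allowed} on an arc if its entry $(i,j)$ vanishes unless $c_i=c_j$, or $\re((c_i-c_j)\xi^\alpha)>0$ on the closure of the arc. A \emph{Stokes system} is a cyclic cover $(I_\ell)$ of the circle $|\xi|=1$, together with matrices $g_\ell$ allowed on $I_\ell\cap I_{\ell+1}$.
\end{definition}

A Stokes system defines a local system $V$ on $\cc^*$, with bases $v_\ell=(v_{\ell,i})$ over the $I_\ell$ and $v_{\ell+1}=g_\ell v_\ell$. For each $c$, the diagonal blocks with $c_i=c_j=c$ define a local system $\gr_c$.

Refining the cover, or changing $v_\ell$ by a matrix allowed on $I_\ell$, gives an \emph{equivalent} system. A system can also be pulled back by $x\mapsto x^m$, $\xi\mapsto\xi^m$. We call it \emph{irreducible} if no pullback is equivalent to a system whose matrices are all block triangular for one nontrivial partition of the indices.

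\begin{proposition}\label{inner}
For an irreducible Stokes system there is a harmonic section $h$ of $\B(V)$ over $\cc^*$ with the following properties.
\begin{enumerate}
\item Over $I_\ell$, it is at bounded distance from the norm with orthogonal basis $v_\ell$ and values $\re(c_i\xi^\alpha)$.
\item There is a finite set $Z\subset\cc^*$ whose complement is covered by flat charts. Each point of $Z\cup\{0,\infty\}$ has a punctured neighborhood covered by finitely many sectors which are flat charts, with functions of the form
\begin{equation}\label{shape}
\lambda=\re(c\,\xi^\alpha)+a\theta+b+\re\varrho(w).
\end{equation}
Here $w$ is the cylinder coordinate at the point, $\varrho$ is small, and $c=0$ except at $\infty$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{An a priori bound}

We first define a model section $h_0$. For small $|\xi|$, let it be an equivariant geodesic in $\B(V)$, parametrized by $\arg\xi$, as in (N3). For large $|\xi|$, choose such a geodesic $\nu_c$ for each $\gr_c$. Over $I_\ell$, let $h_0$ be the direct sum of the norms $\nu_c+\re(c\xi^\alpha)$. These sums agree on overlaps, because the $g_\ell$ are allowed. In between we interpolate along geodesics.

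Put $Y_R=\{|\log|\xi||\leq R\}$. Then $h_0$ is harmonic outside some $Y_{R_1}$. The function $u_V(h_0)$ differs from $\re(\sum c_i\xi^\alpha)+a\arg\xi$, for a suitable $a$, by a bounded function which is harmonic near both ends. Subtracting $1/r$ times this function from $h_0$, we may assume that $u_V(h_0)$ is harmonic.

Let $h_R$ be the harmonic section over $Y_R$ with boundary values $h_0$. Then $u_V(h_R)=u_V(h_0)$.

\begin{lemma}\label{apriori}
The distance $d(h_R,h_0)$ is bounded as $R\rightarrow\infty$, uniformly on $Y_R$.
\end{lemma}

\begin{proof}
The functions $f_k=M_k(h_R,h_0)$ are nonnegative, vanish on $\partial Y_R$, and are subharmonic outside $Y_{R_1}$. Suppose that $D_R=\max f_1\rightarrow\infty$ along a sequence. The maximum is attained on $Y_{R_1}$.

On a fixed disc, $f_k$ is within $O(1)$ of a subharmonic function, and $f_k/D_R$ is uniformly Lipschitz by Lemma \ref{reflection}. So along a subsequence $f_k/D_R$ tends to a bounded subharmonic function on $\cc^*$, which is constant. The constant is $1$ for $k=1$, and $0$ for $k=0,r$. Hence, for some $k$, the gap $\mu_k-\mu_{k+1}$ of the pair $(h_R,h_0)$ tends to infinity uniformly on compact sets.

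\emph{An invariant subspace.} Work on a large connected compact subset of the universal cover. Let $A(\xi)$ and $B(\xi)$ be the subspaces given by Lemma \ref{separation}. By that lemma, for nearby points $\xi,\xi'$ the difference $u_{A(\xi)}-u_{A(\xi')}$ is constant on a ball in $\B(V)$, with fixed center $\nu$ and radius tending to infinity. By connectedness this holds for all $\xi,\xi'$.

Let $A_R$ be the subspace at a base point. It follows that $u_{A_R}$ is invariant under monodromy on this ball, up to an additive constant. The formula of Lemma \ref{separation} also shows that
\begin{equation}\label{subh}
f_k-u_{A_R}(h_0)\quad\text{is subharmonic}
\end{equation}
on any fixed compact set, for large $R$.

Let $\mathbf a_R$ be the Pl\"ucker vector of $A_R$, and $\mathbf a_R'$ its image under monodromy. Take an orthogonal basis for $\nu$ adapted to $A_R$, and lower its values on $A_R$ by $s$. As long as we stay in the ball, the norms of $\mathbf a_R$ and $\mathbf a'_R$ both drop by $ks$. The other coordinate vectors of $\bigwedge^kV$ drop by at most $(k-1)s$. So the components of $\mathbf a'_R$ along them have norm at most $\nu(\mathbf a_R')-s$, where we may let $s\rightarrow\infty$.

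Normalize so that $\nu(\mathbf a_R)$ is bounded, and choose a nonprincipal ultrafilter. Let $K'$ be the field of sequences in $K$ with $\ord$ bounded below, modulo those whose $\ord$ tends to infinity along the ultrafilter. The $\mathbf a_R$ define the Pl\"ucker vector $\mathbf a$ of a monodromy invariant subspace $A\subset V\otimes K'$. Moreover $u_{A_R}(h_0)\rightarrow u_A(h_0)$ locally uniformly along the ultrafilter.

\emph{The subspace respects the Stokes structure.} Give the Pl\"ucker coordinate with index set $J$, in the basis $v_\ell$, the weight $c_J=\sum_{i\in J}c_i$. For large $|\xi|$,
$$
u_A(h_0)=|\xi|^\alpha\psi(\arg\xi)+O(1),\qquad
\psi(\vartheta)=\max_{\mathbf a_J\neq0}\re(c_Je^{i\alpha\vartheta}).
$$
The function $\psi$ is periodic, and $\psi''+\alpha^2\psi\geq0$.

By \eqref{subh}, the mean of $f_k-u_{A_R}(h_0)$ over $0\leq\arg\xi\leq2\pi$ is a convex function of $\log|\xi|$. The mean of $f_k$ is nondecreasing at the inner end and nonincreasing at the outer end. The mean of $u_{A_R}(h_0)$ is constant at the inner end. So it is nonincreasing at the outer end, and the same holds for $u_A(h_0)$. Hence $\int\psi\leq0$, which forces $\psi''+\alpha^2\psi=0$.

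In particular $\psi$ has no corners. So at each $\vartheta$ the maximum is attained by only one value of the weight $c_J$. For a maximizing $J$, the space $A$ has a basis
$$
v_{\ell,i}+\sum_{j\notin J}a_{ij}v_{\ell,j}\qquad(i\in J).
$$
If $a_{ij}\neq0$, then the weight $c_J-c_i+c_j$ occurs in $\mathbf a$. So $c_i=c_j$, or $\re((c_i-c_j)e^{i\alpha\vartheta})>0$. This change of basis is therefore allowed near $\vartheta$.

The last argument uses only which Pl\"ucker coordinates vanish in the bases $v_\ell$. The invariant subspaces with this vanishing pattern form a quasi-projective variety over $K$ with a $K'$-point. It has a point over a finite extension of $K$, and such an extension is $K(x^{1/m})$ by Puiseux's theorem.

After pullback, then, an invariant subspace is spanned near each direction by part of an allowed basis. The number of these vectors with a given $c$ is the same on overlapping arcs, as one sees from the filtration by $\re(c\xi^\alpha)$ in a generic direction. This contradicts irreducibility.
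\end{proof}

\subsection{Passage to the limit}

Extend $h_R$ by $h_0$ outside $Y_R$. For a section $f$ equal to $h_0$ outside a compact set, put $\mathcal E(f)=\int(|\nabla f|^2-|\nabla h_0|^2)$. The numbers $\mathcal E(h_R)$ decrease to $\inf\mathcal E$.

This infimum is finite. Indeed, by Lemmas \ref{apriori} and \ref{reflection}, the $h_R$ are uniformly Lipschitz on $Y_{R_1+1}$. So we can change $h_R$ there, at bounded cost in energy, to make it equal to $h_0$ on $Y_{R_1}$. The result has $\mathcal E\geq0$, because $h_0$ is minimizing on both ends.

Consider the CAT(0) space of $L^2$ sections for a finite measure with positive smooth density. The closed convex hulls of the sets $\{h_R:R\geq j\}$ are bounded and nested, so they have a common point $h$. By convexity, $h$ is the $L^2$ limit of a minimizing sequence for $\mathcal E$ which stays at bounded distance from $h_0$.

On any disc, replace the terms of this sequence by the harmonic maps with the same boundary values. The gain in energy tends to zero. By (H1) and Poincar\'e's inequality, the replacements also tend to $h$ in $L^2$. Their mutual distances are subharmonic, so the convergence is locally uniform. Thus $h$ is harmonic, and it has the first property of Proposition \ref{inner}.

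\subsection{Charts at the ends}

Proposition \ref{ends} applies directly at $0$ and at any point of $\cc^*$. To treat $\infty$, consider a disc of small fixed radius $\epsilon$ in the coordinate $\log\xi$, lying over $I_\ell$ and centered at $\xi_1$. Rescale it to $\dd$, and divide $h$ by $\epsilon\alpha|\xi_1|^\alpha$.

The result is within $O(\epsilon)+O(\epsilon^{-1}|\xi_1|^{-\alpha})$ of a map with orthogonal basis $v_\ell$ and affine values. After a rotation, the horizontal slopes of this map are $\re(c_ie)$, where $e$ is a fixed unit number chosen so that distinct $c_i$ give distinct slopes. We apply Lemma \ref{splitting} to each gap between the slopes. For large $|\xi|$, over a slightly smaller arc, $h$ is therefore the direct sum of its restrictions to the spans of $\{v_{\ell,i}:c_i=c\}$.

On overlaps these restrictions agree as norms on $\gr_c$, since the other blocks of $g_\ell$ contribute terms of strictly smaller norm. We obtain harmonic sections of $\B(\gr_c)$. After subtracting $\re(c\xi^\alpha)$, they are at bounded distance from $\nu_c$, and Proposition \ref{ends} applies to them. Finally $Z$ is finite by Proposition \ref{regularity}. This proves Proposition \ref{inner}. \qed

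\section{The Maximum Principle at a Singular Point}\label{maximum}

\subsection{Slopes on a cylinder}

Fix a cyclic cover and a subordinate partition of unity $\beta_\ell(\theta)$. Let $J$ be an interval. Consider the bundle on $J\times S^1$ given by holomorphic transition matrices $g_\ell(w)$. For a nonzero holomorphic section $U=(U_\ell)$, put
$$
|U|^2=\sum_\ell\beta_\ell|U_\ell|^2,\qquad m_U(\tau)=\log\max_\theta|U(\tau+i\theta)| .
$$

\begin{definition}
A family of such bundles, with $J$ and $g_\ell$ depending on $t$, is \emph{tame} if:
\begin{enumerate}
\item the matrices $g_\ell^{\pm1}$ are uniformly bounded;
\item for each $\epsilon>0$ there is $N$ such that, for large $t$, the interval $J$ is a union of at most $N$ intervals, each of which either has length at most $N$, or has every $g_\ell$ within $\epsilon$ of a constant matrix over it.
\end{enumerate}
\end{definition}

\begin{lemma}\label{slopes}
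For a tame family and large $t$, every section satisfies
$$
m_U'(\tau_2)\geq m_U'(\tau_1)-C
$$
whenever $\tau_1\leq\tau_2$ are at distance at least $1$ from the ends of $J$.
\end{lemma}

\begin{proof}
By Cauchy's estimates the metric has bounded curvature. So $\Delta\log|U|\geq-C_0$, and $m_U''\geq-C_0$. This deals with the intervals of bounded length.

For constant transition matrices with monodromy $e^{2\pi iS}$, a section on the whole cylinder has an expansion $\sum_je^{(S+j)w}U_j$. Call $\kappa\in\rr$ \emph{nonresonant} if its distance from $\re(\operatorname{spec}S)+\zz$ is at least $1/2r$. Such numbers exist in every closed interval of length one. A section which is $O(e^{\kappa\tau})$ on the whole cylinder, with $\kappa$ nonresonant, is zero.

We claim that there are $\epsilon$ and $l$ with the following property. If the $g_\ell$ are within $\epsilon$ of constants on $[\tau-l,\tau+l]$, and $\kappa$ is nonresonant for these constants, then $m_U(s)-\kappa s$ does not attain its maximum over this interval at $s=\tau$. To see this, multiply $U$ by a power of $e^w$, so that $\kappa\in[0,1]$. If the claim failed with $\epsilon\rightarrow0$ and $l\rightarrow\infty$, Montel's theorem would give a nonzero section of the kind just excluded.

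Now let $\tau_1<\tau_2$ lie in an interval where the $g_\ell$ are within this $\epsilon$ of constants. Suppose that the slope drops by more than $2C_0l+3$ between them. Choose a nonresonant $\kappa$ with
$$
m_U'(\tau_1)>\kappa+C_0l+1,\qquad m_U'(\tau_2)<\kappa-C_0l-1 .
$$
Then $m_U(s)-\kappa s$ increases on $[\tau_1,\tau_1+l]$ and decreases on $[\tau_2-l,\tau_2]$. Its maximum over $[\tau_1,\tau_2]$ contradicts the claim.
\end{proof}

Two consequences will be used. First,
\begin{equation}\label{coarse}
m_U(\tau)\leq\max\big(m_U(\tau_1),m_U(\tau_2)\big)+C(\tau_2-\tau_1)\qquad(\tau_1\leq\tau\leq\tau_2).
\end{equation}
Second, if $J$ is unbounded above and $U$ is bounded, then $m_U'\leq C$.

\subsection{The local problem}

Let $\Phi_1,\dots,\Phi_r$ be holomorphic germs at $x=0$, not necessarily distinct, with $\Phi_i(0)$ real. Let $(I_\ell)$ be a cyclic cover. Let $g_\ell$ be invertible matrices of meromorphic germs such that
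$$
(g_\ell)_{ij}\neq0\quad\Longrightarrow\quad\re\Phi_j\leq\re\Phi_i\ \text{ on the sector over } I_\ell\cap I_{\ell+1}.
$$
The inverses then have the same property.

A \emph{solution} is a collection of vectors $y_\ell$, holomorphic on a fixed punctured disc, with $y_{\ell+1}=g_\ell y_\ell$. Put
$$
Y_{\ell,i}=y_{\ell,i}\,e^{-t\Phi_i}.
$$
Let $|Y(x)|$ be the largest of the $|Y_\ell(x)|$ for which $x$ lies over $I_\ell$. A slight shrinking of the arcs changes $|Y|$ by at most a factor $C|x|^{-C}$. The main result of this section is the following.

\begin{proposition}\label{local}
Fix $N_0$ and a sufficiently small radius $x_1$. There are $N$ and $C$ such that, for large $t$, every solution with poles of order at most $N_0$ satisfies
$$
|x|^N|Y(x)|\leq C\max_{|x'|=x_1}|Y(x')|\qquad(0<|x|\leq x_1).
$$
\end{proposition}

Put $d_{ij}=\ord(\Phi_i-\Phi_j)\in\{0,1,\dots,\infty\}$. By Remark \ref{positive}, we may assume that on the overlaps
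\begin{equation}\label{gap}
(g_\ell)_{ij}\neq0,\ d_{ij}<\infty\quad\Longrightarrow\quad\re(\Phi_i-\Phi_j)\geq C^{-1}|x|^{d_{ij}} .
\end{equation}
We study the scales $|x|=t^{-\sigma}$ one at a time. Call an interval of exponents \emph{good} if, for any $0<\sigma_-<\sigma_+$ in it, there is $C$ such that for large $t$ all solutions satisfy
\begin{equation}\label{good}
\sup_{t^{-\sigma_+}\leq|x|\leq t^{-\sigma_-}}|Y|\ \leq\ t^C\max_{|x|=t^{-\sigma_\pm}}|Y| .
\end{equation}
No condition at $x=0$ is imposed here.

\begin{lemma}\label{window}
Every $\sigma_0>0$ has a good neighborhood.
\end{lemma}

\begin{proof}
\emph{Step 1. The Stokes system at this scale.} Put $\alpha=1/\sigma_0$. Say that $i$ and $j$ are in the same class if $d_{ij}\geq\alpha$. Choose a representative $\bar\imath$ in each class, and write
$$
\Phi_i-\Phi_{\bar\imath}=c_ix^\alpha+\text{higher terms}.
$$
If $\alpha$ is not an integer, all the $c_i$ are zero, and the exponent plays no role in what follows.

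Each $g_\ell$ is block triangular with respect to the classes. By \eqref{gap}, the block diagonal parts $g_\ell^0$ form a Stokes system with the numbers $c_i$. Let $V$ be its local system.

The assertion is not affected by a substitution $x\mapsto x^m$. Choose such a substitution, and an equivalent system, so that the matrices are block triangular with as many blocks as possible. The diagonal blocks are then irreducible. We number them so that the basis vectors of block $b$ are expressed in terms of blocks $b'\leq b$.

Define $s$, $L$ and $\xi$ by
$$
ts^\alpha=L=\log(1/s),\qquad x=s\xi .
$$
Thus $L=\sigma_0\log t-\sigma_0\log L$. We work in the window $|\log|\xi||\leq\eta L$. If $\eta<\frac12$ is small enough, then in this window
$$
t(\Phi_i-\Phi_{\bar\imath})=Lc_i\xi^\alpha+o(1).
$$
Also, by \eqref{gap}, the transition coefficients of $Y$ between different classes are $O(\exp(-t^{\epsilon}))$ for some $\epsilon>0$.

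\emph{Step 2. New frames.} Apply Proposition \ref{inner} to each diagonal block, and let $Z$ be the union of the finite sets obtained. Take a finite atlas of $\cc^*-Z$ which is flat for all the blocks. It consists of sectors at the punctures and discs elsewhere. We may assume that each chart lies over one arc of the refined cover, hence over one of the original arcs $I_\ell$.

A basis vector of a chart, belonging to block $b$, is a combination $\sum_j\gamma_j(x)v_{\ell,j}$. To it we attach the holomorphic coordinate
\begin{equation}\label{frame}
U=x^{Mb}\,e^{-\Psi}\sum_j\gamma_j(x)\,y_{\ell,j}\,e^{-t\Phi_{\bar\jmath}} .
\end{equation}
Here $M$ is a large integer, and $\Psi$ is holomorphic on the chart. If $\lambda$ is the value of the basis vector, we take
$$
\re\Psi=L\lambda-\lambda^0\log|\xi|\quad\text{in the sectors at $0$ and $\infty$},\qquad \re\Psi=L\lambda\quad\text{elsewhere}.
$$
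In this formula $\lambda^0$ denotes the part of \eqref{shape} which is affine in $\theta$. Its product with $\log|\xi|$ is harmonic.

By the first property in Proposition \ref{inner}, if $\gamma_j\neq0$ then $\re(c_j\xi^\alpha)\leq\lambda+C$, and similarly for the inverse change of basis. So, apart from the factors $x^{Mb}$, the passage between $Y$ and $U$ is bounded in both directions by $e^{CL}$, with $C$ independent of $M$.

It follows that, for $M$ large, the transition coefficients of $U$ between different blocks are $o(1)$. So are the contributions from different classes. Once $M$ is fixed, $|U|$ and $|Y|$ agree up to a factor $t^C$.

\emph{Step 3. The new frames are tame.} Up to $o(1)$, a nonzero transition coefficient within a block has the form $x^mf(x)e^{\Psi-\Psi'}$, with $f$ holomorphic and $f(0)\neq0$. By \eqref{transition},
$$
\omega:=\lambda'-\lambda+m\geq0
$$
on the overlap. Where $|\xi|^{\pm1}$ is bounded and $\re\Psi=L\lambda$, the modulus of the coefficient is $|f||\xi|^me^{-L\omega}$, which is bounded. On compact sets the other choice of $\Psi$ changes this only by a bounded factor.

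At $0$ and $\infty$ the modulus is $|f|\exp(-L\omega+\omega^0\log|\xi|)$. Take the sectors at all the punctures sufficiently far out, and use Remark \ref{positive}. There are two cases, at each of the punctures.
\begin{itemize}
\item[--] If $\omega$ has a nonzero term $\re(c\xi^\alpha)$ or $\omega^0$, the coefficient is $o(1)$, because $|\log|\xi||\leq L/2$.
\item[--] Otherwise $\omega=\re\varrho$. The coefficient is then a constant of modulus one times $f(x)e^{-L\varrho}$, with an extra factor $\xi^m$ at a point of $Z$. If $\varrho\neq0$, both $\re\varrho$ and $|\varrho|$ are comparable to $e^{-\beta\tau}$ for some $\beta>0$. So $e^{-L\varrho}$ is close to $0$ or to $1$ outside a $\tau$-interval of bounded length.
\end{itemize}
The same applies to the inverse transitions. Thus the frames are tame on the cylinders at $0$ and $\infty$, cut off by the window, and on the infinite cylinders at the points of $Z$. We extend the metrics on these cylinders to the remaining compact part by a partition of unity. The curvature is bounded there as well.

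\emph{Step 4. Crossing the compact part.} Put $\tau=-\log|\xi|$, and let $m(\tau)$ be the logarithm of the maximum of $|U|$ on the corresponding circle. Fix $a$ so that Lemma \ref{slopes} applies for $\tau\leq-a$ and for $\tau\geq a$.

Let $U^*=U\prod_{\xi_0\in Z}(\xi-\xi_0)^{N_1}$. For each $t$, the section $U^*(\xi-\xi_0)^{-N_1}$ is bounded near $\xi_0$. So on the cylinder at $\xi_0$ the slope of $U^*$ is at most $C-N_1$.

Remove a small fixed disc around each $\xi_0$ from the annulus $|\tau|\leq a+1$. On what remains, $\log|U^*|+C\tau^2$ is subharmonic. For $N_1$ large, the slope bound shows that its maximum is not on the boundary of a removed disc. Hence, on this region,
\begin{equation}\label{core}
\log|U|\leq\max\big(m(-a-1),m(a+1)\big)+C .
\end{equation}

Now let $\sigma_\pm$ be close to $\sigma_0$, and let $\tau_-<\tau_+$ correspond to the circles $|x|=t^{-\sigma_\pm}$. Note that $|\tau_\pm|\rightarrow\infty$, even if $\sigma_\pm=\sigma_0$. If they have the same sign, \eqref{good} follows from \eqref{coarse}.

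Otherwise, suppose that the maximum in \eqref{core} is $m(-a-1)$; the other case is symmetric. Then $m(-a)\leq m(-a-1)+C$. By Lemma \ref{slopes}, $m'\leq C$ on $[\tau_-,-a-1]$, so $m(-a-1)\leq m(\tau_-)+CL$. Now \eqref{core} and \eqref{coarse} give \eqref{good} outside the removed discs. We may assume that each of these discs lies over one arc $I_\ell$. The ordinary maximum principle for $Y_\ell$ then gives \eqref{good} inside it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Put $\tau=-\log|x|$ and $\tau_1=-\log x_1$. Let $m(\tau)$ be the logarithm of the maximum of $|Y|$ on the corresponding circle.

\emph{The largest scales.} Choose $\sigma_1>0$ with $\sigma_1d_{ij}<1$ for all finite $d_{ij}$. For $\tau\leq\sigma_1\log t$, the transition coefficients of $Y$ with $\Phi_i\neq\Phi_j$ are $O(\exp(-t^\epsilon))$. The others do not depend on $t$, and define a local system over the field of germs.

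Choose an equivariant geodesic in its building, by (N3). On small arcs it has orthogonal bases with values $\lambda^0_i$ affine in $\theta$. Define coordinates $U$ from $Y$ using these bases and factors $e^{-\Psi_i}$ with $\re\Psi_i=\lambda_i^0\tau$.

Up to $o(1)$, the nonzero transition coefficients of $U$ have modulus $|f(x)|e^{-\omega^0\tau}$. Here $\omega^0$ is identically zero or bounded below by a positive constant. So the coefficients converge to constants as $\tau\rightarrow\infty$, and the frames are tame. Also $|m_U-m|\leq C\tau$. In particular $[0,\sigma_1)$ is good.

\emph{The smallest scales.} If $(g_\ell^{\pm1})_{ij}\neq0$, then $e^{t(\Phi_j-\Phi_i)}$ is bounded on the whole disc $|x|\leq1/t$. So on this disc all the $|Y_\ell|$ agree up to a factor $C|x|^{-C}$. Since $x^{N_0}Y_\ell$ is holomorphic,
\begin{equation}\label{deep}
m(\tau')\leq m(\tau)+C\tau'\qquad(\tau'\geq\tau\geq\log t).
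\end{equation}

\emph{Patching.} By Lemma \ref{window} and compactness, there is an integer $k_0>2/\sigma_1$ such that each subinterval of $[0,2]$ of length $2/k_0$ is good. Put
$$
m_k=\frac{m(k\log t/k_0)}{\log t}\qquad(1\leq k\leq2k_0).
$$
For every integer $j$, the vectors $x^jy_\ell$ form a solution. Apply \eqref{good} to it, with $j$ chosen so that the two boundary terms are as nearly equal as possible. This gives
$$
m_{k+1}-2m_k+m_{k-1}\geq-C .
$$
By \eqref{deep}, the last difference $m_{2k_0}-m_{2k_0-1}$ is at most $C$. Hence all the differences $m_{k+1}-m_k$ are at most $C$.

In particular, $m_U'\leq C$ at some point between the first two sample points. By Lemma \ref{slopes}, $m_U'\leq C$ at all earlier points. Thus
$$
m(\tau)\leq m(\tau_1)+C\tau
$$
up to the first sample point, and therefore at all the sample points. The same bound holds between them by \eqref{good}, and beyond them by \eqref{deep}.
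\end{proof}

\section{Hankel Singular Values}\label{hankel}

We return to the notation of Definition \ref{capacity}. In particular the valuation is trivial. The map $h$ is $G$-equivariant by uniqueness. The harmonic function $u_V\circ h$ is the constant $-p$.

\begin{outline}
The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item[\emph{Step 1.}] We extend $h$ across the unit circle, and express its energy as a flux.
\item[\emph{Step 2.}] We construct a holomorphic frame which is orthonormal for $th$ up to bounded factors, away from a finite set.
\item[\emph{Step 3.}] We use this frame to construct approximants, and to estimate arbitrary ones.
\end{itemize}
\end{outline}

\subsection{Reflection in the circle}

Let $B=K^q\oplus0\subset V$. Near a boundary circle, $h$ takes values close to $-1$ on $W=W_x$ and close to $0$ on $B$. So $h=h_W\oplus h_B$ over some annulus $\rho_0\leq|z|\leq1$, which we may assume free of branch points, with $1/\rho_0<R_0$.

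\begin{lemma}
After an extension of scalars, $h_W$ and $h_B$ extend harmonically and equivariantly across the boundary.
\end{lemma}

\begin{proof}
A component of the preimage of $\{\rho_0<|z|<1/\rho_0\}$ is an annulus with coordinate $\zeta=z^{1/m}$. Its field of meromorphic functions $K'\supset K$ has the involution $f^*(\zeta)=\overline{f(1/\bar\zeta)}$. The Hermitian form $\sum f_if_i^*$ on $K'^q$ is anisotropic, since it is positive on $|\zeta|=1$.

Duality with respect to this form is an isometric involution $\nu\mapsto\nu^\dagger$ of $\B(K'^q)$. Its only fixed point is the zero norm. Indeed, anisotropy gives $\nu^\dagger(v)\geq-\nu(v)$ for $v\neq0$, so a fixed norm has nonnegative values; and duality changes the signs of the values.

On a slightly smaller symmetric annulus, solve the Dirichlet problem with data $h_B(\zeta)$ on the inner circle and $h_B(1/\bar\zeta)^\dagger$ on the outer circle. By uniqueness the solution is symmetric, so it is the zero norm on $|\zeta|=1$. By uniqueness again, it agrees with $h_B$ on the inner half, and it is equivariant. The same argument applies to $h_W+1$, using $W\cong K^p$.
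\end{proof}

Let $\phi=u_B\circ h$. It descends to a harmonic function on a neighborhood of $\TT$, vanishing on $\TT$.

\begin{lemma}\label{flux}
The mean of $\phi$ on the circle $|z|=\rho$ is $\capa(F)\log\rho$.
\end{lemma}

\begin{proof}
The function $\frac12\sum\lambda_i^2$ descends to a Lipschitz function of $z$. By Proposition \ref{regularity}, it is smooth on the closed disc outside a finite set, and its Laplacian is the energy density $\sum|\nabla\lambda_i|^2$. On $\TT$ its outer normal derivative is $-\partial_n(u_W\circ h)=\partial_n\phi$. So Green's formula gives $\int_\TT\partial_n\phi=2\pi\capa(F)$.
\end{proof}

\subsection{An almost orthonormal frame}

By Propositions \ref{regularity} and \ref{ends}, over a closed disc of radius slightly larger than $1$, the complement of a finite set in $X$ has a finite atlas of simply connected flat charts. They are discs, and sectors at the punctures. We take the atlas $G$-invariant. Over a neighborhood of $\TT$ we take each basis to be the union of bases of $W$ and of $B$.

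Let $P(z)$ be a polynomial vanishing at the branch points and at the images of the punctures. We also require it to vanish at the images of the zeros and poles, in the closures of the charts, of the nonzero entries and the determinants of the bases and transition matrices. Choose $\rho<1<R$ close to $1$, so that $P$ has no zero on the circles of these radii. Put $\dd_R=\{|z|\leq R\}$.

A holomorphic vector $Q=(Q_1,Q_2)$ with values in $\cc^q\oplus\cc^p$ pairs with the basis vectors. Put
$$
\|Q\|_t(z)=\max|Q\cdot v_i|(x)\,e^{-t\lambda_i(x)},
$$
the maximum being over $i$, over the points $x$ above $z$, and over the charts containing $x$. By \eqref{transition} and equivariance, any one chart gives the same value up to a factor $C|P|^{-C}$. In the same way, on $\TT$,
\begin{equation}\label{boundary}
\|Q\|_t\quad\text{and}\quad|Q_1|+e^t|FQ_1-Q_2|\quad\text{agree up to a factor } C|P|^{-C}.
\end{equation}

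Away from the zeros of $P$, an invariant partition of unity gives a smooth Hermitian metric $|\cdot|_t$ comparable to $\|\cdot\|_t$. On compact sets its curvature is bounded uniformly in $t$. Indeed, if $\lambda_i=\re\Phi_i$, the holomorphic coordinates $(Q\cdot v_i)e^{-t\Phi_i}$ have bounded transition matrices.

\begin{proposition}\label{global}
There are $N$ and $C$ such that, for large $t$ and all $Q$ continuous on $\dd_R$ and holomorphic inside,
$$
|P|^N\|Q\|_t\leq C\max_{|z|=R}\|Q\|_t\qquad\text{on }\dd_R .
$$
\end{proposition}

\begin{proof}
At a point above a zero of $P$, take the sectors of Proposition \ref{ends}. The values of $h$ are bounded there and $\Lambda=0$, so the terms $a_i\theta$ vanish. In a suitable root $x$ of the local coordinate, the $\lambda_i$ are therefore real parts of holomorphic germs $\Phi_i$. By \eqref{transition}, the functions $y_{\ell,i}=Q\cdot v_{\ell,i}$ form a solution of a local problem as in \S\ref{maximum}, with poles of bounded order.

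Choose $x_1$ so small that Proposition \ref{local} applies, and that
$$
\max_{|x|=x_1/2}|P|\leq\tfrac23\min_{|x|=x_1}|P| .
$$
Outside the discs $|x|<x_1/2$, the function $\log|Q|_t+N\log|P|+C|z|^2$ is subharmonic, with $C$ independent of $N$. For large $N$, Proposition \ref{local} shows that its maximum on $|x|=x_1/2$ is less than its maximum on $|x|=x_1$. So its overall maximum is attained on $|z|=R$. This proves the estimate outside the discs, and Proposition \ref{local} extends it inside.
\end{proof}

We use the following theorem of Donaldson \cite{Donaldson}. On a compact Riemann surface with nonempty boundary, any smooth Hermitian metric on a holomorphic bundle over the boundary extends to a flat Hermitian metric, smooth up to the boundary. On a disc this is the classical matrix spectral factorization.

\begin{corollary}\label{theta}
For large $t$ there is an invertible $r\times r$ matrix function $\Theta$, continuous on $\dd_R$ and holomorphic inside, such that
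$$
C^{-1}|P|^N|f|\leq\|\Theta f\|_t\leq C|P|^{-N}|f|\qquad(f\in\cc^r).
$$
\end{corollary}

\begin{proof}
Choose $\Theta$ with columns orthonormal for $|\cdot|_t$ on $|z|=R$. The upper bound is Proposition \ref{global}. Since $\sum\lambda_i=-p$, the function $e^{pt}|\det\Theta|$ is bounded above and below on $|z|=R$, and hence on $\dd_R$. The lower bound follows from Cramer's rule, after increasing $N$.
\end{proof}

On the circle $|z|=\rho$, let $\|Q_1\|_t$ denote the part of $\|Q\|_t$ coming from the basis vectors in $B$. It depends only on $Q_1$. The volume of a $q\times q$ matrix $S$, measured in this norm, is comparable to $|\det S|e^{-t\phi}$.

\subsection{The two bounds}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The upper bound.} Apply Donaldson's theorem to the trivial bundle of rank $q$ on $\rho\leq|z|\leq1$. On $\TT$ we take the standard metric, and on $|z|=\rho$ a smooth metric comparable to $\|\cdot\|_t$. Diagonalize the unitary holonomy, and multiply an orthonormal flat frame by powers $z^{\beta}$ with $0\leq\beta<1$ to make it single-valued.

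This gives an invertible holomorphic matrix $S$ on the annulus. It is unitary on $\TT$, and $\|Sf\|_t$ is comparable to $|f|$ on $|z|=\rho$. So $\log|\det S|$ is $0$ on $\TT$ and $t\phi+O(1)$ on $|z|=\rho$. By Lemma \ref{flux}, the winding number of $\det S$ is $t\capa(F)+O(1)$.

Let $k\geq0$ be an integer, and consider the $r\times q$ matrix $Q^0=(z^kS,\,Fz^kS)$. Its columns annihilate $W$, so $\|Q^0\|_t\leq C\rho^k$ on $|z|=\rho$. With $N$ large, put
$$
Q^1(z)=\frac{P(z)^N\Theta(z)}{2\pi i}\oint_{|\zeta|=\rho}\frac{\Theta(\zeta)^{-1}Q^0(\zeta)}{P(\zeta)^N}\,\frac{d\zeta}{\zeta-z}.
$$
The matrix $Q$ which equals $Q^1$ for $|z|<\rho$, and $Q^0+Q^1$ for $\rho<|z|\leq1$, has no jump. So it is holomorphic in $\dd$ and continuous on the closure. By Corollary \ref{theta} and \eqref{boundary}, on $\TT$ we have
$$
Q_1=z^kS+O(\rho^k),\qquad FQ_1-Q_2=O(\rho^ke^{-t}),
$$
with constants independent of $k$ and $t$.

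Fix $k$ so that the first error is at most $\frac12$. Then $Q_1^{-1}$ is bounded on $\TT$, and $\det Q_1$ has $t\capa(F)+O(1)$ zeros in $\dd$. This number is the codimension of $Q_1H^2$ in $H^2(\cc^q)$. On this subspace $H_F$ has norm at most $Ce^{-t}$, because $FQ_1f\equiv(FQ_1-Q_2)f$ modulo $H^2$. So $s_n(F)\leq Ce^{-t}$ as soon as $n\geq t\capa(F)+C$.

\emph{The lower bound.} Suppose that $t$ is large and $s_n(F)<e^{-t}$. The matrix form of the Adamyan--Arov--Krein theorem \cite{Treil}, \cite[Chapter 4]{Peller} gives a $q\times q$ Blaschke--Potapov product $Q_1$ of degree at most $n$, and a matrix $Q_2\in H^\infty$, such that
$$
\|FQ_1-Q_2\|_{L^\infty(\TT)}\leq e^{-t}.
$$
Put $Q=(Q_1,Q_2)$. By \eqref{boundary} and Corollary \ref{theta}, for a suitable $N$ the bounded holomorphic matrix $P^N\Theta^{-1}Q$ has norm at most $C$ on $\TT$. The same then holds on $|z|=\rho$.

Hence $\|Q_1\|_t\leq C$, and so $|\det Q_1|\leq Ce^{t\phi}$, on that circle. Now $\det Q_1$ is a Blaschke product of degree at most $n$. By Jensen's formula, the mean of $\log|\det Q_1|$ on $|z|=\rho$ is at least $n\log\rho$. Lemma \ref{flux} gives
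$$
n\log\rho\leq t\capa(F)\log\rho+C,
$$
that is, $n\geq t\capa(F)-C$. This is the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
We may assume that $\varphi(0)=\infty$. The map $\varphi$ extends holomorphically across $\TT$, so $\tilde F=F\circ\varphi$ is admissible. It is not single-valued in $\dd$, since otherwise $F$ would be meromorphic on the sphere.

If $F_n$ is rational of McMillan degree at most $n$, without poles on $E$, then $H_{F_n\circ\varphi}$ has rank at most $n$. So $\sup_E\|F-F_n\|\geq s_n(\tilde F)$.

For the converse we use Glover's bound \cite{Glover}. A rational matrix function with poles in $\dd$ can be approximated on $\TT$, by one of degree at most $n$ with poles in $\dd$, with error at most $2\sum_{k\geq n}s_k$.

Apply this to a long partial sum of the negative part of the Laurent series of $\tilde F$. The partial sums converge uniformly, and their Hankel operators converge in trace norm. By Theorem \ref{main}, we obtain an approximant of degree at most $n$ to the negative part, with error at most $Ce^{-n/\capa(\tilde F)}$.

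Finally apply the Faber operator of $E$, which is bounded in the uniform norm for these sets \cite{Gaier}. It takes the negative part of $\tilde F$ to $F$, up to a constant. It takes a rational function $f$ with poles in $\dd$ to a rational function with the same principal parts as $f\circ\varphi^{-1}$, so it preserves the McMillan degree.
\end{proof}

\section{An Example with Two Branch Points}\label{example}

Let $0<a<1$, and let $\omega$ be the root of unity $e^{2\pi i/r}$. Put
$$
y=\left(\frac{z-a}{z+a}\right)^{1/r},\qquad y(\infty)=1 .
$$
On the $y$-sphere, the preimage of $\{|z|\geq1\}$ is the union of $r$ disjoint closed Jordan domains $\Delta_j=\omega^j\Delta_0$, where $1\in\Delta_0$.

Choose a subset $I\subset\zz/r$ with $p$ elements. Consider the $p\times r$ matrix with rows
$$
v_j=\big(1,\omega^jy,\dots,(\omega^jy)^{r-1}\big),\qquad j\in I .
$$
Let $A_1$ be formed by its first $q$ columns and $A_2$ by the last $p$. Put $F_I=-A_2^{-1}A_1$. Each entry of $F_I$ is a constant times a power of $y$, and the subspace $W$ is the span of these rows.

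Let $\lambda$ be the harmonic function on the complement of the $\Delta_j$ which equals $-1$ on $\partial\Delta_j$ for $j\in I$, and $0$ on the other boundary curves. Consider the norm with orthogonal basis $(v_j)_{j\in\zz/r}$ and values $\lambda(\omega^jy)$. It defines a harmonic map with a single flat chart, and it has the required boundary values. By uniqueness it is $h$. Therefore
$$
\capa(F_I)=\frac1{2\pi}\int|\nabla\lambda|^2 .
$$
This is the classical capacity of the plane condenser with plates $\bigcup_{j\in I}\Delta_j$ and $\bigcup_{j\notin I}\Delta_j$.

Taking $p=1$ gives the exact order of simultaneous approximation of $y^{-1},\dots,y^{-(r-1)}$ on $\{|z|\geq1\}$, by rational functions with a common denominator. For $r=2$ the capacity is, by symmetry, half that of the condenser $(\TT,[-a,a])$, in agreement with \eqref{GRformula}.

\section{Outlook}

Theorem \ref{main} determines the singular values up to bounded factors, but it does not identify these factors. We end with two questions.

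\begin{question}
Is the sequence $e^{n/\capa(F)}s_n(F)$ asymptotically almost periodic, with frequencies determined by the spectral cover of $h$?
\end{question}

The definition of the capacity extends to functions with infinitely many branches, and to functions with a branch point over the circle on another sheet. Our proof does not cover these cases.

\begin{question}
For such functions, by how much can the number of singular values larger than $e^{-t}$ differ from $t\capa(F)$?
\end{question}

\end{document}
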